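\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ed}{\mathsf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}

\title{The localization threshold for random surfaces\\ with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A random surface on $\Z^d$, $d\geq 3$, is expected to be localized whenever its potential $U$ grows fast enough.
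We determine how fast is enough, for all even potentials that are nondecreasing on the half-line.
The threshold is $U(x)=\frac1d\log x$, far below the growth needed for integrability of $e^{-U}$.
Above it the surface is localized, and below it the surface does not exist in large boxes.
At the threshold both localization and delocalization occur.
If $x^{1/d}e^{-U(x)}$ is bounded, the surface is localized when this function ends up sufficiently far below its supremum, and it is delocalized in every dimension when the function converges to its supremum.
We also find the exact critical order of the moments of the height.
The proofs combine a concentration inequality for inhomogeneous Lipschitz functions with a multiscale Peierls argument for the logarithms of the Lipschitz constants.
\end{abstract}

\section{Introduction}

\subsection{Overview}

The random surface with potential $U$ on a finite set $\Lambda\subset\Z^d$ is the random function $\varphi:\Z^d\to\R$ that vanishes outside $\Lambda$ and has the law
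\begin{align}
\mu_\Lambda(d\varphi)=\frac1{Z_\Lambda}\exp\Big(-\sum_{e\in\Ed_\Lambda}U(\nabla_e\varphi)\Big)\prod_{v\in\Lambda}d\varphi_v. \label{eqn:model}
\end{align}
Here $\Ed_\Lambda$ is the set of edges with at least one endpoint in $\Lambda$.
The surface is called localized if the laws of $\varphi_v$ are tight as $v$ and $\Lambda$ vary.
For $U(x)=x^2$ we obtain the Gaussian free field, which is localized exactly when $d\geq3$.
Brascamp, Lieb and Lebowitz \cite{BLL} conjectured that localization in $d\geq 3$ persists for all even potentials with $\int e^{-\alpha U}<\infty$ for every $\alpha>0$; see also \cite[Open Problem 1]{Vel}.

In this paper we consider \emph{monotone} potentials.
By this we mean that $U:\R\to[0,\infty]$ is even and nondecreasing on $[0,\infty)$, with $U(0)=U(0+)=0$.
The potential may be nonconvex or discontinuous, it may have flat pieces, and it may take the value $\infty$.
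Within this class, how slowly can $U$ grow without destroying localization?

The best result known to us is due to Sellke \cite{Sel}, and it requires growth at least like $(1+\epsilon)\log x$.
This is the point at which the weight $e^{-U}$ of a single edge becomes integrable.
But the lattice has $d$ edges per vertex, so the heights share the cost of a large gradient with their neighbours.
A surface that fluctuates on the scale $x$ gains a factor $x$ per vertex in entropy and pays a factor $e^{-dU(x)}$ per vertex in energy.
The relevant quantity is therefore
\begin{align}
g(x)=x^{1/d}e^{-U(x)},\qquad x>0. \label{eqn:g}
\end{align}

We show that $g$ does decide the question.
The surface is localized in $d\geq3$ if $g(x)\to0$, however slowly.
It is still localized if $\limsup_{x\to\infty}g(x)$ is a small enough fraction of $\sup g$, where the admissible fraction depends only on $d$.
If instead $g$ converges to its finite supremum, then the surface is delocalized in every dimension, and even its gradients diverge.
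Thus the threshold is $\frac1d\log x$, and the additive constant at infinity drives a phase transition.

Two difficulties arise.
First, a monotone potential need not have any curvature, so we cannot compare the surface with a Gaussian field.
We write it as a mixture of uniformly distributed Lipschitz functions with random, edge-dependent Lipschitz constants, and we prove a concentration inequality for each component.
Secondly, at the threshold a large region can have huge Lipschitz constants at a cost that does not grow with their size, apart from a boundary term.
We show that their logarithms are controlled by a solid-on-solid energy, and we use it in boxes of random size.

\subsection{Related work}

The literature on upper bounds for \eqref{eqn:model} falls into three groups.\\

\noindent
(i) \textbf{Convex potentials.}
Uniformly convex potentials were treated in \cite{BLL}.
Magazinov and Peled \cite{MaP} proved localization on the torus when $U$ is convex and $U''>0$ almost everywhere, and Dario \cite{Dar} treated a class of convex potentials with linear pieces.
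We follow \cite{MaP} in combining a concentration inequality with a percolation estimate for the places where it is effective.
In two dimensions, logarithmic lower bounds for the variance are known in great generality \cite{BLL,MiP}, and a scaling limit for uniform Lipschitz functions on the triangular lattice has recently been announced \cite{OAIlip}.\\

\noindent
(ii) \textbf{Gaussian mixtures.}
If $e^{-U}$ is a mixture of centered Gaussian densities, then the surface is a Gaussian field with random conductances.
This representation is the basis of \cite{BK,BS,BrS}.
For recent work on the universality class of the Gaussian free field with nonconvex potentials, see \cite{BCS}.\\

\noindent
(iii) \textbf{Monotone potentials.}
The closest work is \cite{Sel}.
It proves localization under the condition $U'(x)\geq\min(\epsilon x,(1+\epsilon)/x)$, on a class of graphs that includes $\Z^d$ for $d\ge3$, by dominating the surface with a Gaussian mixture.
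On $\Z^d$, and for $U'(x)\geq\min(\epsilon x,\kappa/x)$ with $\kappa>3$, it also gives a tail bound with exponent $2d(\kappa-1)$.
The representation of monotone potentials by random Lipschitz constants is Khinchin's representation of unimodal laws; it was used for random surfaces by Cohen-Alloro and Peled \cite{CAP}.\\

\noindent
We are not aware of an earlier localization result on $\Z^d$ with a nonintegrable edge weight, or of a delocalization result for a monotone potential in dimension $d\geq3$.
Our only input that is not classical is the centered logarithmic Brunn--Minkowski inequality from the recent preprint of Liu, Sun and Xiong \cite{LSX}, which extends the symmetric case \cite{OAI}.

\subsection{Outline of the paper}

Section \ref{sec:lip} contains the concentration theory for Lipschitz functions with arbitrary deterministic constraints.
Section \ref{sec:main} states the results on random surfaces: localization in Section \ref{sec:loc}, delocalization in Section \ref{sec:deloc}, and a discussion in Section \ref{sec:disc}.
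Appendix \ref{app:peierls} provides a general percolation lemma, and Appendix \ref{app:proofs} contains the remaining proofs.

\subsection{Notation}

We assume $d\geq2$ throughout.
The set of nearest-neighbour edges of $\Z^d$ is $\Ed$, each edge has a fixed orientation, and $\nabla_ef$ is the increment of $f$ along $e$.
We identify $\R^\Lambda$ with the functions on $\Z^d$ that vanish outside $\Lambda$.
Distances and diameters refer to the maximum norm.
Two vertices at distance one are $*$-adjacent; without the star, paths and connectivity refer to $\Ed$.
The box of radius $\ell$ around $z$ is $Q_\ell(z)$, and its \emph{shell} is the connected set of vertices at distance exactly $\ell$ from $z$.
For a vertex set $Q$, we write $\Ed(Q)$ for the edges with both endpoints in $Q$.
The symbol $|\cdot|$ denotes cardinality, Euclidean norm or volume of the appropriate dimension.
Constants $c,C>0$ may change from line to line and never depend on $\Lambda$.

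\section{Concentration for inhomogeneous Lipschitz functions}\label{sec:lip}

Fix a finite nonempty set $\Lambda$ and \emph{widths} $w\in(0,\infty)^\Ed$.
The functions obeying these constraints form a symmetric convex polytope,
\begin{align*}
K(w)=\{\varphi\in\R^\Lambda:|\nabla_e\varphi|\leq w_e\text{ for all }e\in\Ed\},\qquad V(w)=|K(w)|.
\end{align*}
The uniform law on $K(w)$ has no curvature, so its stiffness must come from the facets.
Write $\nabla_e\varphi=\langle n_e,\varphi\rangle$ with $n_e\in\R^\Lambda$.
For each facet $F$ of $K(w)$, fix an edge $e(F)$ such that $|\nabla_{e(F)}\varphi|=w_{e(F)}$ on $F$.
We define
\begin{align*}
\omega_e=\frac1{V(w)}\sum_{F:\,e(F)=e}\frac{|F|}{|n_e|},\qquad
\D_w(f)=\sum_{e\in\Ed}\frac{\omega_e}{w_e}(\nabla_ef)^2.
\end{align*}
Our first bound rests on the following result, which is \cite[Theorem 1.1]{LSX} with $t=1/2$.

\begin{theorem}[Liu, Sun and Xiong]\label{thm:LSX}
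Let $K_1,K_2\subset\R^n$ be convex bodies with centroids at the origin and support functions $h_1,h_2$. Then
\begin{align*}
\big|\{x\in\R^n:\langle x,y\rangle\leq\sqrt{h_1(y)h_2(y)}\text{ for all }y\in\R^n\}\big|\geq\sqrt{|K_1|\,|K_2|}.
\end{align*}
\end{theorem}

\noindent
The theorem is stated there for $n\geq2$, and it is trivial for $n=1$.
We apply it to a convex set and its reflection.
The classical Brunn--Minkowski inequality is used in a similar way in \cite{ABV} to prove concentration for uniformly convex bodies.

\begin{theorem}[Concentration]\label{thm:conc}
If $K'\subset K(w)$ is a convex body with centroid $m$, then
\begin{align*}
|K'|\leq V(w)\exp\big(-\tfrac12\D_w(m)\big).
\end{align*}
\end{theorem}

\noindent
A given edge may carry no facet at all, so $\D_w$ does not control each gradient separately.
The next result shows that nearby facets always compensate.
Let $\operatorname{dist}_w$ be the path metric in which the edge $e$ has length $w_e$.
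For $e_0=\{x,y\}$, let $\mathcal N(e_0)$ be the set of edges having an endpoint $z$ with $\operatorname{dist}_w(z,\{x,y\})<6w_{e_0}$.

\begin{theorem}[Local coercivity]\label{thm:coercive}
If $\mathcal N=\mathcal N(e_0)$ is finite, then for all $f\in\R^\Lambda$,
\begin{align*}
(\nabla_{e_0}f)^2\leq 9\,w_{e_0}^2\,4^{|\mathcal N|}\,|\mathcal N|\sum_{e\in\mathcal N}\frac{\omega_e}{w_e}(\nabla_ef)^2.
\end{align*}
\end{theorem}

\noindent
Hence $\D_w$ dominates the usual Dirichlet form wherever the widths are not too large and short edges do not form long paths.

\section{Localization and delocalization of the surface}\label{sec:main}

Let $U$ be a monotone potential, and let $g$ be as in \eqref{eqn:g}.
We put
\begin{align*}
\kappa=\liminf_{x\to\infty}\frac{U(x)}{\log x}\in[0,\infty],\qquad g^*=\sup_{x>0}g(x),\qquad
\rho=\frac1{g^*}\limsup_{x\to\infty}g(x),
\end{align*}
where $\rho\in[0,1]$ is defined if $g^*<\infty$.
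Both $\kappa$ and $\rho$ are unchanged when the heights are rescaled.
Note that $g^*<\infty$ implies $\kappa\geq1/d$, and that $\kappa>1/d$ implies $g^*<\infty$ and $\rho=0$.
Let $\Lambda_n=\{1,\dots,n\}^d$.

\begin{proposition}\label{prop:exist}
If $g^*<\infty$, then $0<Z_\Lambda<\infty$ for every finite $\Lambda$.
If $\kappa<1/d$, then $Z_{\Lambda_n}=\infty$ for all large $n$.
\end{proposition}

\noindent
Suppose from now on that $g^*<\infty$.
Then $\pi((x,\infty))=e^{-U(x+)}$ defines a probability measure $\pi$ on $(0,\infty)$.
We work with the joint law
\begin{align}
\P(d\varphi,dw)=\frac1{Z_\Lambda}\mathbf 1_{\{\varphi\in K(w)\}}\,d\varphi\prod_{e\in\Ed}\pi(dw_e). \label{eqn:joint}
\end{align}
Integrating out the widths gives $\mu_\Lambda$.
The widths have density $V(w)/Z_\Lambda$ with respect to the product measure, and given the widths, $\varphi$ is uniform on $K(w)$.

\subsection{Localization}\label{sec:loc}

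Let $\sigma_\Lambda=1$ if $d\geq3$, and $\sigma_\Lambda=\sqrt{\log(2+\diam\Lambda)}$ if $d=2$.
This is the order of the fluctuations of the Gaussian free field in a box.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $U$ be a monotone potential with $g^*<\infty$.
\begin{enumerate}[(i)]
\item For every $p\in(0,1)$ there is an $\epsilon=\epsilon(d,p)>0$, not depending on $U$, such that $\rho<\epsilon$ implies
\begin{align}
\E|\varphi_v|^p\leq C\sigma_\Lambda^p\qquad\text{for all finite }\Lambda\text{ and all }v\in\Lambda, \label{eqn:moment}
\end{align}
with $C=C(U,d,p)$.
\item If $\rho=0$, then \eqref{eqn:moment} holds for every $0<p<2d\kappa-1$.
\item If $p>2d\kappa-1$, then $\E|\varphi_v|^p=\infty$ for all finite $\Lambda$ and all $v\in\Lambda$.
\end{enumerate}
\end{theorem}

\noindent
In particular, for $d\geq3$ the surface is localized whenever $U(x)-\frac1d\log x\to\infty$.
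Its variance is bounded if $\kappa>\frac3{2d}$, and infinite if $\frac1d<\kappa<\frac3{2d}$.
For monotone potentials, the integrability assumption of \cite{BLL} means $\kappa=\infty$, so their conjecture for this class is a special case of part (ii).

\begin{remark}
The exponent $2d\kappa-1$ exceeds the exponent $2d(\kappa-1)$ of the upper bound in \cite{Sel}.
It is incompatible with the lower bound of order $t^{-2d(\kappa-1)}$ stated in that preprint.
The case $\Lambda=\{v\}$, in which $\varphi_v$ has a density proportional to $e^{-2dU}$, confirms the value $2d\kappa-1$.
\end{remark}

\subsection{Delocalization at the threshold}\label{sec:deloc}

The restriction on $\rho$ in Theorem \ref{thm:main}(i) cannot be removed.

\begin{theorem}\label{thm:deloc}
Let $U$ be a monotone potential such that $g(x)\to g^*<\infty$ as $x\to\infty$.
Then, for every $T>0$,
\begin{align*}
\frac1{|\Ed_{\Lambda_n}|}\sum_{e\in\Ed_{\Lambda_n}}\mu_{\Lambda_n}\big(|\nabla_e\varphi|\leq T\big)\longrightarrow0\qquad\text{as }n\to\infty.
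\end{align*}
In particular, the surface is not localized, whatever the dimension.
\end{theorem}

\noindent
An example is $U(x)=\frac1d\log(1+|x|)$.
To see the transition within one family, take $b\in[0,1]$ and
\begin{align}
e^{-U_b(x)}=\mathbf 1_{\{|x|\leq1\}}+b\,|x|^{-1/d}\,\mathbf 1_{\{|x|>1\}}. \label{eqn:family}
\end{align}
Then $\rho=b$.
For $d\geq 3$, the surface is localized for small $b>0$ and delocalized for $b=1$, although these potentials differ by a bounded function.

\subsection{Discussion}\label{sec:disc}

Table \ref{tab:regimes} summarizes the regimes.
The growth exponent $\kappa$ decides localization unless $\kappa=1/d$, and it cannot decide that case.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
Potential & Surface & Uniformly bounded moments\\ \hline\hline
$\kappa>1/d$ & localized & $p<2d\kappa-1$\\
$\kappa=1/d$, $\rho=0$ & localized & $p<1$\\
$0<\rho<\epsilon(d,p)$ & localized & the given $p<1$\\
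$g(x)\to g^*<\infty$ & delocalized & none\\
$\kappa<1/d$ & undefined in large boxes & ---
\end{tabular}
\caption{Monotone potentials on $\Z^d$, $d\geq3$.}
\label{tab:regimes}
\end{table}

We do not locate the transition inside the critical case.
For the family \eqref{eqn:family}, we do not know whether there is a single critical value of $b$.
We also leave open the critical potentials for which $g$ is unbounded, and the moment of order exactly $2d\kappa-1$.
Finally, monotonicity and the zero boundary values are both needed to make $K(w)$ convex and symmetric, so our method says nothing about double-well potentials or tilted surfaces.

\appendix

\section{A multiscale Peierls argument}\label{app:peierls}

Let $(w_e)_{e\in\Ed}$ be any family of random variables, and put $\F_Q=\sigma(w_e:e\notin\Ed(Q))$.
The following lemma is of a type familiar from Boolean percolation with random radii; compare \cite{Gou}.

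\begin{lemma}\label{lem:peierls}
For $z\in\Z^d$ and $\ell\geq1$, let $A_{z,\ell}$ be an event determined by $(w_e)_{e\in\Ed(Q_\ell(z))}$.
Suppose that $\P(A_{z,\ell}\mid\F_{Q_\ell(z)})\leq q_\ell$ almost surely, where
\begin{align}
\sum_{\ell\geq1}11^d\ell^{2d}e^{\ell}q_\ell\leq\frac12. \label{eqn:summable}
\end{align}
Call $z$ marked if $A_{z,\ell}$ occurs for some $\ell$.
Then the probability that a $*$-path of marked vertices leads from a given vertex $x$ to distance at least $n$ is at most $e^{-n/5}$.
\end{lemma}

\begin{proof}
Given such a path, attach to each of its vertices a box whose event occurs.
Go through the boxes in order of decreasing radius, and keep each box that is disjoint from those already kept.
Every vertex of the path then lies in $Q_{2\ell}(z)$ for some kept box $Q_\ell(z)$.
Hence there are distinct kept boxes with centers $z_1,\dots,z_k$ and radii $\ell_1,\dots,\ell_k$ such that $x\in Q_{2\ell_1}(z_1)$, the endpoint of the path lies in $Q_{2\ell_k}(z_k)$, and the distance from $z_i$ to $z_{i+1}$ is at most
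\begin{align*}
2\ell_i+2\ell_{i+1}+1\leq5\ell_i\ell_{i+1}.
\end{align*}
In particular, $n\leq5\sum_i\ell_i$.
For given radii there are at most $\prod_i11^d\ell_i^{2d}$ choices of centers.
The boxes are disjoint, so successive conditioning bounds the probability of each choice by $\prod_iq_{\ell_i}$.
The total is at most
\begin{align*}
e^{-n/5}\sum_{k\geq1}\Big(\sum_{\ell\ge1}11^d\ell^{2d}e^\ell q_\ell\Big)^k\leq e^{-n/5}. &\qedhere
\end{align*}
\end{proof}

\section{Proofs of the main results}\label{app:proofs}

After some preliminaries, we prove the results of Section \ref{sec:lip} in Section \ref{sec:pf-lip}.
Section \ref{sec:widths} controls the random widths, and Section \ref{sec:holes} describes the regions where they are unfavourable.
The theorems of Section \ref{sec:main} are proved in Sections \ref{sec:pf-loc} and \ref{sec:pf-deloc}.

\subsection{Preliminaries about symmetric convex bodies}

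Let $K\subset\R^n$ be a symmetric convex body.
We use two consequences of the Brunn--Minkowski inequality.
\begin{itemize}
\item[(P1)] The volume of the section $K\cap\{\langle y,\cdot\rangle=t\}$ is even in $t$ and nonincreasing in $|t|$, for each $y\neq0$.
\item[(P2)] If $R:\R^n\to\R^r$ is linear and $B\subset\R^r$ is closed, convex and symmetric, then $|K\cap R^{-1}(B+y)|\leq|K\cap R^{-1}B|$ for all $y\in\R^r$.
\end{itemize}
Property (P2) is Anderson's inequality \cite{And}.
It holds because the Minkowski average of the set on the left and its reflection lies in the set on the right.

By (P1), under the uniform law on $K(w)$ the density of $\nabla_e\varphi$ at $\pm w_e$ is at most $1/(2w_e)$, for $e\in\Ed_\Lambda$.
Together with the decomposition of $K(w)$ into cones over its facets, this gives
\begin{align}
\omega_ew_e\leq1,\qquad\sum_e\omega_ew_e=|\Lambda|. \label{eqn:omega}
\end{align}
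Also by (P1), halving one width reduces the volume by a factor of at most two.
Thus, for any finite edge set $\mathcal N$,
\begin{align}
\big|\{\varphi\in K(w):|\nabla_e\varphi|\leq w_e/2\text{ for all }e\in\mathcal N\}\big|\geq2^{-|\mathcal N|}V(w). \label{eqn:halving}
\end{align}

\subsection{Concentration and coercivity}\label{sec:pf-lip}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Put $m_e=\nabla_em$ and $w_e'=(w_e^2-m_e^2)^{1/2}$, which is positive because $m$ is an interior point of $K(w)$.
The bodies $K_1=K'-m$ and $K_2=m-K'$ have their centroids at the origin.
Their support functions satisfy
\begin{align*}
h_1(\pm n_e)\leq w_e\mp m_e,\qquad h_2(\pm n_e)\leq w_e\pm m_e.
\end{align*}
Theorem \ref{thm:LSX} therefore yields $|K'|\leq V(w')$.

Let $n=|\Lambda|$.
The support function of $K(w')$ at the unit normal of the facet $F$ of $K(w)$ is at most $w'_{e(F)}/|n_{e(F)}|$.
Minkowski's first inequality \cite[Theorem 7.2.1]{Sch} and \eqref{eqn:omega} give
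\begin{align*}
\Big(\frac{V(w')}{V(w)}\Big)^{1/n}\leq\frac1n\sum_e\omega_ew_e'=1-\frac1n\sum_e\omega_e(w_e-w_e').
\end{align*}
The claim follows from $w_e-w_e'\geq m_e^2/(2w_e)$ and $1-t\leq e^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coercive}]
Write $e_0=\{x,y\}$ and $w_0=w_{e_0}$, and assume that $f(x)\neq f(y)$.
Let $P$ be the nearest-point projection of $\R$ onto the interval with endpoints $f(x)$ and $f(y)$.
Define
\begin{align*}
h(z)=\frac{P(f(z))-P(0)}{f(y)-f(x)},\qquad\chi(z)=\Big(1-\frac{\operatorname{dist}_w(z,\{x,y\})}{6w_0}\Big)_+,\qquad\psi=\chi h.
\end{align*}
Then $\psi\in\R^\Lambda$, $|\nabla_{e_0}\psi|=1$, and $\nabla_e\psi=0$ for $e\notin\mathcal N$.
Since $|h|\leq1$,
\begin{align}
|\nabla_e\psi|\leq|\nabla_eh|+\frac{w_e}{6w_0},\qquad|\nabla_eh|\leq\frac{|\nabla_ef|}{|\nabla_{e_0}f|}. \label{eqn:psi}
\end{align}

Let $\varphi$ belong to the set in \eqref{eqn:halving}.
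The ray $\varphi+t\psi$ leaves $K(w)$ at some time $t\leq\frac32w_0$, because of the constraint at $e_0$.
It leaves through a facet $F$ that is not parallel to $\psi$.
The edge $e=e(F)$ thus belongs to $\mathcal N$ and satisfies $t|\nabla_e\psi|\geq w_e/2$, so that $|\nabla_e\psi|\geq w_e/(3w_0)$.
By \eqref{eqn:psi}, this implies $|\nabla_e\psi|\leq2|\nabla_eh|$.

The set in \eqref{eqn:halving} is therefore covered by the prisms $F-[0,\frac32w_0]\psi$ over facets with these properties.
Such a prism has volume $\frac32w_0|F|\,|\nabla_e\psi|/|n_e|$.
Hence
\begin{align*}
2^{-|\mathcal N|}\leq3w_0\sum_{e\in\mathcal N}\omega_e\frac{|\nabla_ef|}{|\nabla_{e_0}f|}.
\end{align*}
The Cauchy--Schwarz inequality and $\omega_ew_e\leq1$ complete the proof.
\end{proof}

\subsection{Bounds for the random widths}\label{sec:widths}

We work under \eqref{eqn:joint}, and rescale the heights so that $g(2)\geq g^*/2$.
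Then
\begin{align*}
\pi((1,\infty))\geq e^{-U(2)}\geq g^*/4.
\end{align*}
The \emph{level} of an edge is $u_e=\max(\lceil\log w_e\rceil,0)$.
Put $\gamma(0)=1$, and $\gamma(j)=g(e^{j-1})/g^*\leq1$ for $j\geq1$.
Since $\pi((x,\infty))\leq x^{-1/d}g(x)$, we have
\begin{align}
\pi(u_e=j\mid w_e>1)\leq7\,\gamma(j)\,e^{-j/d},\qquad j\geq1. \label{eqn:prior}
\end{align}

Fix a box $Q=Q_\ell(z)$ and an array $u=(u_e)_{e\in\Ed(Q)}$ of levels.
For an integer $s\geq0$, call $e\in\Ed(Q)$ open if $u_e\leq s$, and closed otherwise.
Let $a(s)$ be the number of closed edges.
Let $k(s)$ be the number of connected components of the open subgraph of $Q$ that do not meet the shell; isolated vertices count as components.
We define
\begin{align*}
\Psi(u)=\sum_{s\geq0}\Big(\frac{a(s)}d-k(s)\Big),\qquad O(u)=\sum_{x\in Q}\osc_x(u),
\end{align*}
where $\osc_x(u)$ is the difference between the largest and the smallest level of an edge of $\Ed(Q)$ at $x$.
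Finally, let $S(u)$ be the sum of the levels of the edges with both endpoints in the shell.
We call the radius $\ell$ \emph{low at $z$} if $S(u)\leq\ell^d$.

The functional $\Psi$ is the energy at the threshold minus the entropy.
The first lemma bounds it from below by a solid-on-solid energy.

\begin{lemma}\label{lem:energy}
All terms of $\Psi$ are nonnegative, and $\Psi(u)\geq O(u)/(6d)$.
If $k(s)\geq1$, then $a(s)/d-k(s)\geq1$ and $a(s)\geq2d$.
\end{lemma}

\begin{proof}
Fix $s$, and let $\deg(x)$ be the number of closed edges at $x$, so that $\sum_x\deg(x)=2a(s)$.
Let $I$ be the set of isolated vertices outside the shell.
A component that avoids the shell has $2d$ boundary edges if it is a single vertex, and at least $4d-2\geq3d$ otherwise.
All of these edges are closed, so
\begin{align*}
2d\,k(s)\leq\sum_{x\in I}\deg(x)+\frac23\sum_{x\notin I}\deg(x)=2a(s)-\frac13\sum_{x\notin I}\deg(x).
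\end{align*}
Thus $a(s)/d-k(s)$ is at least $1/(6d)$ times the number of vertices that have both an open and a closed edge.
A vertex $x$ has this property for exactly $\osc_x(u)$ values of $s$, which proves the first assertions.

If $k(s)\geq1$, then at least $2d$ closed edges join the union of the $k(s)$ components to its complement.
Counting these edges at their outer endpoints as well gives $2a(s)\geq2d\,k(s)+2d$.
\end{proof}

\noindent
The next estimate is uniform in the widths outside the box.
It is essential that its constant does not depend on $U$.

\begin{lemma}\label{lem:box}
For $\eta\in(0,1)$ there is a constant $C_\eta\geq1$, depending only on $d$ and $\eta$, with the following property.
If $\mathcal A$ is a set of arrays on which $S\leq\ell^d$, then
\begin{align*}
\P(u\in\mathcal A\mid\F_Q)\leq e^{C_\eta\ell^d}\sup_{u\in\mathcal A}\Big[e^{-(1-\eta)\Psi(u)}\prod_{e\in\Ed(Q)}\gamma(u_e)\Big].
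\end{align*}
\end{lemma}

\begin{proof}
\underline{Comparison of volumes:}
Let $A=\{e\in\Ed(Q):w_e>1\}$, and let $w^\circ$ be obtained from $w$ by replacing the widths in $A$ by $1$.
Let $T$ be a spanning tree of $Q$ that minimizes $\sum_{e\in T}u_e$.
We claim that
\begin{align}
V(w^\circ)\leq V(w)\leq6^{|Q|}\,V(w^\circ)\prod_{e\in T}e^{u_e}. \label{eqn:volumes}
\end{align}
The first inequality is clear.
For the second, consider the space of functions on $Q$ that vanish at $z$, which has dimension $r=|Q|-1$, and its subsets
\begin{align*}
B=\{f:|\nabla_ef|\leq1\text{ for }e\in\Ed(Q)\},\qquad B_T=\{f:|\nabla_ef|\leq e^{u_e}\text{ for }e\in T\}.
\end{align*}
The set $B$ contains $[0,1]^r$.
The gradients along $T$ are volume-preserving coordinates, so $|B_T+\frac12B|\leq\prod_{e\in T}(2e^{u_e}+1)$.
A maximal packing by translates of $\frac12B$ with centers in $B_T$ shows that $B_T$ is covered by at most $6^r\prod_{e\in T}e^{u_e}$ translates of $B$.
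The linear map $R\varphi=(\varphi_x-\varphi_z)_{x\in Q}$ sends $K(w)$ into $B_T$, and $K(w)\cap R^{-1}B\subset K(w^\circ)$.
Now \eqref{eqn:volumes} follows from (P2).

\underline{The probability of one array:}
By Kruskal's algorithm, the number of edges of $T$ with level above $s$ is the number of components of the open subgraph, minus one.
The number of components that meet the shell is at most one plus the number of closed edges in the shell.
Summing over $s$ gives
\begin{align*}
\sum_{e\in T}u_e\leq S(u)+\sum_{s\ge0}k(s).
\end{align*}
Condition on the set $A$ and on all widths outside $A$.
The widths in $A$ then have a density proportional to $V$ with respect to the product of the measures $\pi(\cdot\mid w_e>1)$.
By \eqref{eqn:volumes}, this density is at most $6^{|Q|}\prod_{e\in T}e^{u_e}$.
We use \eqref{eqn:prior} and $\sum_eu_e=\sum_sa(s)$, and then average over the additional conditioning.
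For every array $u$, this gives
\begin{align}
\P(u\mid\F_Q)\leq e^{C\ell^d}\,e^{S(u)-\Psi(u)}\prod_e\gamma(u_e),\qquad C=C(d). \label{eqn:array}
\end{align}

\underline{Summation:}
Fix an edge $e_0$ in the shell.
On $\mathcal A$ we have $u_{e_0}\leq S(u)\leq\ell^d$, so Lemma \ref{lem:energy} gives
\begin{align*}
S(u)-\eta\Psi(u)\leq2\ell^d-\frac\eta{6d}\big(O(u)+u_{e_0}\big).
\end{align*}
Choose a spanning tree of the line graph of $Q$.
The sum of $|u_e-u_{e'}|$ over its edges is at most $2d\,O(u)$, and these differences together with $u_{e_0}$ determine $u$.
Therefore
\begin{align*}
\sum_u\exp\Big(-\frac\eta{6d}\big(O(u)+u_{e_0}\big)\Big)\leq\Big(\sum_{j\in\Z}e^{-\eta|j|/(12d^2)}\Big)^{|\Ed(Q)|}.
\end{align*}
Summing \eqref{eqn:array} over $\mathcal A$ completes the proof.
\end{proof}

\noindent
We next show that low radii are easy to find.
Stopping at the first such radius is in the spirit of Ruelle's estimates for unbounded spins \cite{Rue}.
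Let $H_{z,\ell}$ be the event that $\ell$ is low at $z$ and that no radius in $[\ell/2,\ell)$ is low at $z$.

\begin{lemma}\label{lem:low}
For every $A\geq1$ there is an $\epsilon=\epsilon(d,A)>0$ such that $\rho<\epsilon$ implies
\begin{align*}
\P(H_{z,\ell}\mid\F_{Q_\ell(z)})\leq e^{-A\ell^d}\qquad\text{for all }\ell\geq\ell_0(U,d,A).
\end{align*}
Moreover, if no radius in $[L,2L]$ is low at $z$, then almost surely $H_{z,\ell}$ occurs for some $\ell>2L$.
\end{lemma}

\begin{proof}
Let $\theta\in(0,\frac14)$, and suppose that $\rho<\epsilon<1$.
Choose $J$ such that $\gamma(j)\leq\epsilon$ for $j>J$.
In this proof, $c$ depends only on $d$.
Consider an array in $H_{z,\ell}$.
Summing over the shells with radii in $[\ell/2,\ell)$ gives $\sum_eu_e\geq c\ell^{d+1}$.

If at least $\theta\ell^d$ edges have level above $J$, then $\prod_e\gamma(u_e)\leq\epsilon^{\theta\ell^d}$.
Otherwise the function
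\begin{align*}
f(x)=\Big(\max_{e\in\Ed(Q),\,e\ni x}u_e-J\Big)_+,\qquad x\in Q,
\end{align*}
is supported on at most $2\theta\ell^d$ vertices.
It satisfies $\sum_xf(x)\geq c\ell^{d+1}$ once $\ell$ is large compared with $J$.
By the isoperimetric inequality in a box \cite{BL}, a set $X\subset Q$ with $|X|\leq|Q|/2$ is joined to $Q\setminus X$ by at least $c|X|^{1-1/d}$ edges.
Applying this to the sets $\{f>s\}$ and summing over $s$ gives
\begin{align*}
\sum_{e\in\Ed(Q)}|\nabla_ef|\geq\frac c{\theta^{1/d}\ell}\sum_xf(x)\geq c\,\theta^{-1/d}\ell^d.
\end{align*}
For adjacent $x,y$ we have $|f(x)-f(y)|\leq\osc_x(u)+\osc_y(u)$.
Hence $\Psi(u)\geq c\,\theta^{-1/d}\ell^d$ by Lemma \ref{lem:energy}.

Now apply Lemma \ref{lem:box} with $\eta=\frac12$.
First choose $\theta$ so that $c\,\theta^{-1/d}/2\geq A+C_{1/2}$, and then $\epsilon$ so that $\theta\log(1/\epsilon)\geq A+C_{1/2}$.
This proves the bound.

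Outside $\Ed_\Lambda$ the widths are independent with law $\pi$, and their levels have finite mean.
By Markov's inequality, the probability that $\ell$ is low tends to one as $\ell\to\infty$.
So almost surely there is a smallest low radius $\ell\geq L$.
If $\ell>2L$, then $H_{z,\ell}$ occurs.
\end{proof}

\subsection{The geometry of the bad vertices}\label{sec:holes}

Given $M>1$ and $N\in\N$, call a vertex $z$ \emph{bad} if one of the following holds:
\begin{itemize}
\item[(B1)] some edge at $z$ has width larger than $M$;
\item[(B2)] some self-avoiding path of $N$ edges from $z$ has total width less than $6M$.
\end{itemize}

\begin{lemma}\label{lem:bad}
Suppose that $\rho<\epsilon(d,1)$, with $\epsilon$ from Lemma \ref{lem:low}.
Then $M$ and $N$ can be chosen, depending only on $U$ and $d$, so that the following holds.
The probability that a $*$-path of bad vertices leads from a given vertex to distance $n$ is at most $e^{-n/5}$.
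\end{lemma}

\begin{proof}
We cover badness by three families of events, each of which contributes at most $\frac16$ to the sum in \eqref{eqn:summable}.
The claim then follows from Lemma \ref{lem:peierls}.

The first family consists of the events $H_{z,\ell}$ with $\ell>2L$.
By Lemma \ref{lem:low} and $d\geq2$, its contribution is small enough if $L$ is large.

For $L\leq\ell\leq2L$, the second family consists of the events that $\ell$ is low at $z$ and (B1) holds.
On such an event, a path from $z$ to the shell shows that $O(u)\geq\log M-\ell^d$.
By Lemmas \ref{lem:energy} and \ref{lem:box}, its conditional probability is at most $e^{C\ell^d}M^{-1/(12d)}$.
We choose $M$ large, given $L$.
By Lemma \ref{lem:low}, the first two families cover (B1) almost surely.

The third family is (B2), with $\ell=N=\lceil12M/\delta\rceil$ for some $\delta>0$.
A path as in (B2) has at least $N/2$ edges of width less than $\delta$.
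Given all other widths, the density of $w_e$ with respect to $\pi$ is nondecreasing, since $V$ is.
So the conditional probability of $\{w_e<\delta\}$ is at most $\pi((0,\delta))$.
Hence (B2) has conditional probability at most $(4d)^N\pi((0,\delta))^{N/2}$, which is small enough for small $\delta$, whatever the value of $N$.
\end{proof}

\noindent
We fix $M$ and $N$ in this way.
The \emph{hull} of a $*$-connected component $\mathcal C$ of bad vertices is the set of vertices that cannot be joined to infinity by a path avoiding $\mathcal C$.
It is $*$-connected and has the same diameter as $\mathcal C$.
Let $\Delta(z)$ be the largest diameter of a hull that contains $z$, and put $\Delta(z)=0$ if there is none.
A component whose hull contains $z$ meets both rays from $z$ along the first coordinate axis.
If it meets one of them at distance $j$, its diameter is at least $j$.
Lemma \ref{lem:bad} therefore gives
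\begin{align}
\P(\Delta(z)\geq n)\leq\sum_{j\geq0}e^{-\max(n,j)/10}\leq Ce^{-cn}. \label{eqn:hole-tail}
\end{align}
So almost surely every hull is contained in a maximal one.
We call the maximal hulls \emph{holes}, and we call a vertex \emph{free} if it lies in no hole.
Free vertices are not bad.
For a hole $H$, let $\partial H$ be the set of vertices outside $H$ that are $*$-adjacent to $H$.

\begin{lemma}\label{lem:holes}
The set $\partial H$ is connected and consists of free vertices.
Distinct holes are disjoint and are not $*$-adjacent.
\end{lemma}

\begin{proof}
Let $H$ be the hull of $\mathcal C$, and let $y\in\partial H$.
There is a path from $y$ into $H$ inside a unit cube, and its first vertex in $H$ belongs to $\mathcal C$.
Hence $\partial H$ is the set of vertices that are $*$-adjacent to $\mathcal C$ and can be joined to infinity avoiding $\mathcal C$.
For a finite $*$-connected set $\mathcal C$, this set is connected by a theorem of Kesten and of Deuschel and Pisztora; see \cite[Lemma 2.1]{DP} and \cite{Tim}.

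Suppose that $y$ lies in the hull of another component $\mathcal C'$.
No unit cube that meets $\mathcal C$ meets $\mathcal C'$.
So $y$ and $\mathcal C$ lie in one connected component of $\Z^d\setminus\mathcal C'$, and this component is finite.
The hull of $\mathcal C'$ then contains $H\cup\{y\}$, which contradicts maximality.
Thus $y$ is free.
A second hole is $*$-connected and avoids $\partial H$, so the last assertion follows.
\end{proof}

\noindent
It remains to control the widths inside a hole.
If $z$ lies in a hole, let $b(z)$ be the smallest $t\geq M$ such that $z$ can be joined to the complement of that hole by edges of width at most $t$.
Put $b(z)=M$ for free vertices.

\begin{lemma}\label{lem:escape}
Let $U$ and $p$ be as in part (i) or part (ii) of Theorem \ref{thm:main}, with $\epsilon(d,p)$ small enough.
Then there are $p'>p$ and $C$ such that, for all $z$ and all integers $s\geq1$,
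\begin{align*}
\P(b(z)>e^s)\leq Cs^2e^{-p's}.
\end{align*}
\end{lemma}

\begin{proof}
If $p<1$, put $\beta=1/d$ and $C_\beta=1$.
Otherwise we are in part (ii), and we choose $\beta\in(1/d,\kappa)$ with $2d\beta-1>p$.
In both cases $\gamma(j)\leq C_\beta e^{-(\beta-1/d)j}$ for some $C_\beta\geq1$.
Choose $\eta\in(0,1)$ with
\begin{align*}
p':=2d\beta-1-2\eta>p,
\end{align*}
and put $C_2=C_\eta+d\,3^d\log C_\beta$.
We may assume that $s$ is large.
Let $L$ be the largest integer with $C_2(2L)^d\leq\eta s$, so that $L^d\geq c_2s$ for $c_2=\eta/(4^dC_2)$.
We use Lemma \ref{lem:low} with $A=\max(1,p'/c_2)$.
If $p<1$, then $A$ depends only on $d$ and $p$, and we take $\epsilon(d,p)=\min(\epsilon(d,A),\epsilon(d,1))$.
If $\rho=0$, then every $A$ is admissible.

\underline{Reaching a shell:}
Suppose that $\ell\in[L,2L]$ is low at $z$, but that $z$ is not joined to the shell of $Q_\ell(z)$ by edges of level at most $s$.
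Then $k(r)\geq1$ for $r=0,\dots,s$.
By Lemma \ref{lem:energy}, $\Psi(u)\geq s$ and $\sum_eu_e\geq2ds$.
Lemma \ref{lem:box} bounds the probability of this event by
\begin{align*}
\exp\big(C_2\ell^d-(1-\eta)s-2d(\beta-1/d)s\big)\leq e^{-p's}.
\end{align*}

\underline{A chain of shells:}
Let $y_j=z+(2Lj,0,\dots,0)$ for $0\leq j\leq s^2$.
By Lemma \ref{lem:low}, outside an event of probability at most $Cs^2e^{-p's}$ there is a low radius in $[L,2L]$ at every $y_j$.
All edges in the corresponding shells have level at most $(2L)^d\leq s$.
Consecutive shells intersect, because the shell with the smaller radius is connected and has vertices both inside and outside the other box.

Hence, outside an event of probability at most $Cs^2e^{-p's}$, edges of width at most $e^s$ join $z$ to a vertex at distance at least $s^2$.
This vertex lies outside the hole of $z$ unless $\Delta(z)\geq s^2$, and \eqref{eqn:hole-tail} completes the proof.
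\end{proof}

\subsection{Localization}\label{sec:pf-loc}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\underline{Claims (i) and (ii):}
We condition on $w$ and bound $f(v)$ for an arbitrary $f\in K(w)$.

Call an edge good if both of its endpoints are free.
A good edge $e$ has $w_e\leq M$.
Since (B2) fails at both endpoints, $\mathcal N(e)$ lies within distance $N$ of $e$.
Summing Theorem \ref{thm:coercive} over the good edges gives
\begin{align}
\sum_{e\text{ good}}(\nabla_ef)^2\leq C\,\D_w(f). \label{eqn:good}
\end{align}

Let $\Lambda'\supset\Lambda$ be a cube with the same diameter as $\Lambda$.
For each hole $H$, choose a vertex $x_H\in\partial H$.
If $H\not\subset\Lambda'$, we choose $x_H$ outside $\Lambda'$; this is possible because every vertex outside $\Lambda'$ starts a ray that avoids $\Lambda'$.
Define $\tilde f=f$ on the free vertices, and $\tilde f=f(x_H)$ on each hole $H$.
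Then $\tilde f$ vanishes outside $\Lambda'$.

If $v$ lies in a hole $H$, it is joined to $x_H$ inside $H\cup\partial H$ by a self-avoiding path of edges with width at most $b(v)$.
Therefore
\begin{align}
|f(v)-\tilde f(v)|\leq Y:=C(1+\Delta(v))^d\,b(v). \label{eqn:Y}
\end{align}

For $e=\{x,y\}$, put $\Delta_e=\max(\Delta(x),\Delta(y))$.
By Lemma \ref{lem:holes}, $\nabla_e\tilde f$ equals $\nabla_ef$ if $e$ is good, and it vanishes if neither endpoint is free.
If $e$ joins a hole $H$ to $\partial H$, then the connectedness of $\partial H$ gives
\begin{align*}
(\nabla_e\tilde f)^2\leq C(1+\Delta_e)^d\sum_{e'\in\Ed(\partial H)}(\nabla_{e'}f)^2.
\end{align*}
There are at most $C(1+\diam H)^d$ such edges $e$ for each hole.
Every edge $e'$ in the sum is good and belongs to $\Ed(\partial H)$ for at most $3^d$ holes.
With \eqref{eqn:good}, we obtain
\begin{align}
\sum_e\frac{(\nabla_e\tilde f)^2}{(1+\Delta_e)^{2d}}\leq C\,\D_w(f). \label{eqn:reroute}
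\end{align}

Let $G$ be the Green function of the graph Laplacian in $\Lambda'$ with zero boundary values, and let $\theta_e=\nabla_eG(v,\cdot)$.
Then $\tilde f(v)=\sum_e\theta_e\nabla_e\tilde f$, and $\sum_e\theta_e^2=G(v,v)\leq C\sigma_\Lambda^2$.
By \eqref{eqn:Y}, \eqref{eqn:reroute} and the Cauchy--Schwarz inequality,
\begin{align}
|f(v)|\leq Y+\sqrt{\mathcal R\,\D_w(f)},\qquad\mathcal R=C\sum_e\theta_e^2(1+\Delta_e)^{2d}. \label{eqn:pointwise}
\end{align}
The quantities $Y$ and $\mathcal R$ depend on $w$, but not on $f$.

For $t>0$, consider the convex set $K'=\{\varphi\in K(w):\varphi_v\geq Y+t\sqrt{\mathcal R}\}$.
If it has positive volume, its centroid $m$ belongs to it, so $\D_w(m)\geq t^2$ by \eqref{eqn:pointwise}.
Theorem \ref{thm:conc} and symmetry yield
\begin{align*}
\P\big(|\varphi_v|\geq Y+t\sqrt{\mathcal R}\,\big|\,w\big)\leq2e^{-t^2/2},
\end{align*}
and hence $\E|\varphi_v|^p\leq C(\E Y^p+\E\mathcal R^{p/2})$.
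Lemma \ref{lem:escape}, the bound \eqref{eqn:hole-tail} and H\"older's inequality give $\E Y^p\leq C$.
By \eqref{eqn:hole-tail} and Minkowski's inequality, $(\E\mathcal R^q)^{1/q}\leq C_q\sigma_\Lambda^2$ for every $q\geq1$.
This proves \eqref{eqn:moment}.

\underline{Claim (iii):}
Choose $a$ such that, with probability at least $\frac12$, all neighbours $y$ of $v$ have $|\varphi_y|\leq a$.
On this event, given the other heights, $\varphi_v$ has a density proportional to $\prod_ye^{-U(x-\varphi_y)}$.
The normalizing constant is at most $\int\exp(-2dU((|x|-a)_+))\,dx$, which is finite because $g$ is bounded.
Thus $\P(t/4\leq\varphi_v\leq t/2)\geq c\,te^{-2dU(t)}$ for $t\geq2a$, and
\begin{align*}
\E|\varphi_v|^p\geq c\,t^{p+1}e^{-2dU(t)}.
\end{align*}
The right-hand side is unbounded along a sequence $t\to\infty$ with $U(t)/\log t\to\kappa$.
\end{proof}

\subsection{Existence and delocalization}\label{sec:pf-deloc}

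\begin{proof}[Proof of Proposition \ref{prop:exist}]
Positivity of $Z_\Lambda$ follows from $U(0+)=0$.
If $g^*<\infty$, then $e^{-U(x)}\leq C(1+|x|)^{-1/d}$.
Grouping the edges by direction and applying H\"older's inequality gives
\begin{align*}
Z_\Lambda\leq C^{|\Ed_\Lambda|}\prod_{i=1}^d\Big(\int\prod_{e\in\Ed_\Lambda\text{ in direction }i}\frac{d\varphi}{1+|\nabla_e\varphi|}\Big)^{1/d},
\end{align*}
where each integral is taken once over $\R^\Lambda$.
Each integral factorizes over the maximal segments of $\Lambda$ in direction $i$.
A segment with $r$ vertices contributes the $(r+1)$-fold convolution of $(1+|x|)^{-1}$, evaluated at zero.
This is finite by Young's inequality, because the function belongs to $L^{(r+1)/r}(\R)$.

Restricting the integral in \eqref{eqn:model} to $[0,x]^{\Lambda_n}$ gives
\begin{align*}
Z_{\Lambda_n}\geq x^{n^d}\exp\big(-dn^{d-1}(n+1)U(x)\big),\qquad x>0.
\end{align*}
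If $\kappa<1/d$ and $n$ is large, the right-hand side is unbounded in $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
The assumption implies that $U$ is finite everywhere.
Put $h=\log(g^*/g)\geq0$.
Then $h(x)\to0$ as $x\to\infty$, and $h\geq1$ on some interval $(0,x_0]$.
For $\lambda>1$,
\begin{align}
h(x)-h(\lambda x)=U(x)-U(\lambda x)+\tfrac1d\log\lambda. \label{eqn:h}
\end{align}
Since $|\Ed_{\Lambda_n}|/d-|\Lambda_n|=n^{d-1}$, the substitution $\varphi\mapsto\lambda\varphi$ in $Z_{\Lambda_n}$ yields
\begin{align}
\E\exp\Big(\sum_{e\in\Ed_{\Lambda_n}}\big[h(|\nabla_e\varphi|)-h(\lambda|\nabla_e\varphi|)\big]\Big)=\lambda^{n^{d-1}}. \label{eqn:scaling}
\end{align}

Fix $\eta>0$.
Choose $R$ such that $h\leq\eta$ on $[R,\infty)$, and then $\lambda$ such that $\frac1d\log\lambda\geq1+U(R)$.
For all $x>0$,
\begin{align*}
h(x)-h(\lambda x)\geq\mathbf 1_{\{x\leq x_0\}}-\eta.
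\end{align*}
Indeed, this is clear if $\lambda x\geq R$, and it follows from \eqref{eqn:h} if $\lambda x<R$.
Jensen's inequality in \eqref{eqn:scaling} now gives
\begin{align*}
\frac1{|\Ed_{\Lambda_n}|}\sum_{e\in\Ed_{\Lambda_n}}\P(|\nabla_e\varphi|\leq x_0)\leq\eta+\frac{\log\lambda}{d(n+1)}.
\end{align*}
Letting $n\to\infty$ and then $\eta\to0$ proves the claim for $T\leq x_0$.
By \eqref{eqn:joint} and (P1), the density of $\nabla_e\varphi$ is even and nonincreasing on the half-line.
So $\P(|\nabla_e\varphi|\leq T)\leq(T/x_0)\,\P(|\nabla_e\varphi|\leq x_0)$ for $T>x_0$, and the claim holds for every $T$.
Tightness of the heights would imply tightness of the gradients, so the surface is not localized.
\end{proof}

\end{document}
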